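\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\S{{\mathbb S}}
\def\F{{\mathcal F}}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Exact Gaussian inequalities for spherical means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two extremal principles of Gauss space are shown to hold, with no error term, for random points on a sphere of large dimension whose mutual angles are fixed. The first is the Gaussian Brascamp--Lieb inequality, with the same exponents and constant one, for every non-degenerate configuration. In particular, spherical means are hypercontractive exactly in Nelson's range. The second is Borell's noise stability theorem: among sets of given measures, concentric caps uniquely maximize the measure of pairs at a given acute angle.
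\end{abstract}

\maketitle

\section{{\bf Introduction}}

\noindent
Let $R$ be an $m\times m$ correlation matrix, and let $Z_1,\dots,Z_m$ be jointly Gaussian vectors in $\R^n$, each with the standard law $\gamma_n$, such that ${\rm cov}(Z_i,Z_j)=R_{ij}I_n$. If $R\le P={\rm diag}(p_1,\dots,p_m)$ in the sense of quadratic forms, then
\begin{equation}\label{GBL}
\E\prod_{j=1}^m f_j(Z_j)\le\prod_{j=1}^m\|f_j\|_{L^{p_j}(\gamma_n)}
\end{equation}
for all measurable $f_j\ge0$. This is a form of the Brascamp--Lieb inequality \cite{BL}, cf.\ \cite{CDP}. For $m=2$ it is Nelson's hypercontractivity theorem \cite{N}. A finer result for $m=2$ is due to Borell \cite{Bo}: if $R_{12}>0$ and the measures of $A$ and $B$ are given, then $\P\{Z_1\in A,\,Z_2\in B\}$ is maximal for parallel half-spaces.

We study these two statements on the unit sphere $\S^{n-1}$ with its uniform distribution $\sigma$. Bobkov and Duggal \cite{BD} carried the Gaussian covariance identity to the sphere by means of $0$-homogeneous functions, and used it to refine spherical concentration. Such a transfer makes the angles between the points random. Accordingly, their mixing measure is an average of the laws of pairs at a fixed angle. One may ask whether the sharp Gaussian inequalities hold for each of these laws separately.

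For $n>m$, take unit vectors $\theta_1,\dots,\theta_m$ in $\R^n$ with Gram matrix $R$. Let $\mu_R$ be the law of $(U\theta_1,\dots,U\theta_m)$, where $U$ is Haar distributed in $O(n)$. Every $O(n)$-invariant probability measure on $(\S^{n-1})^m$ is a mixture of such laws. The norms below are taken with respect to $\sigma$.

\vskip4mm
{\bf Theorem 1.1.} {\sl Let $m\ge2$, $1<p_1,\dots,p_m<\infty$ and $0<\delta<1$. There is $n_0$, depending on these parameters only, with the following property. If $n\ge n_0$ and the correlation matrix $R$ satisfies $\delta I_m\le R\le P$, then, for all measurable $f_j\ge0$ on $\S^{n-1}$,
\begin{equation}\label{main}
\int\prod_{j=1}^m f_j(x_j)\,d\mu_R(x)\le\prod_{j=1}^m\|f_j\|_{p_j}.
\end{equation}
}

The conditions $R\le P$ and $p_j>1$ are necessary (Section 7). So, for a positive definite $R$, the theorem determines all finite exponents for which \eqref{main} holds in high dimensions.

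For $m=2$ and $R_{12}=t$, we write $\mu_t$ in place of $\mu_R$. The corresponding Markov operator is the spherical mean
$$
S_tf(x)=\E\,f\big(tx+\sqrt{1-t^2}\,\omega\big),
$$
where $\omega$ is uniform on the unit sphere of $x^\perp$. Choosing $p_1=q/(q-1)$ and $p_2=p$, we obtain:

\vskip4mm
{\bf Corollary 1.2.} {\sl Let $1<p<q<\infty$ and $n\ge n_0(p,q)$. The inequality
$$
\|S_tf\|_q\le\|f\|_p
$$
holds for all $f$ on $\S^{n-1}$ if and only if $t^2\le\frac{p-1}{q-1}$.}

\vskip4mm
Our second theorem is the counterpart of Borell's.

\vskip4mm
{\bf Theorem 1.3.} {\sl Let $0<\delta<\frac12$ and $n\ge n_0(\delta)$. Suppose that $t$ and the measures of the Borel sets $A,B\subset\S^{n-1}$ belong to $[\delta,1-\delta]$. If $A^*$ and $B^*$ are concentric caps with the same measures as $A$ and $B$, then
\begin{equation}\label{caps}
\mu_t(A\times B)\le\mu_t(A^*\times B^*).
\end{equation}
Equality holds only if $A$ and $B$ are concentric caps, up to null sets.}

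\vskip4mm
Passing to the complement of $B$, we see that caps with opposite centers give the minimum.

Let us compare these statements with earlier work. Sharp hypercontractivity on the sphere was proved by Mueller and Weissler for the heat semi-group \cite{MW} and by Beckner for the Poisson kernel \cite{Be}. The kernel of $S_t$ is singular, and these operators do not form a semi-group. Their $L^p$--$L^q$ boundedness, with constants depending on $n$, goes back to Littman \cite{Li}. Klartag and Regev \cite{KR} obtained estimates for $t=0$ from the hypercontractivity of the heat semi-group. On the discrete cube, Polyanskiy \cite{Po} bounded the analogous averages up to a dimension-free factor. The heat flow method of Carlen, Lieb and Loss \cite{CLL}, as developed in \cite{BCLM}, gives \eqref{main} for $R=I_m$ with all $p_j=2$, with no restriction on the dimension. In this case Theorem 1.1 allows any exponents greater than one, once $n$ is large.

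The inequality \eqref{caps} is known when $\mu_t$ is replaced with a measure whose density is a non-decreasing function of $\la x,y\ra$. This is the theorem of Baernstein and Taylor \cite{BT}; see also Feige and Schechtman \cite{FS}. Their two-point symmetrization relies on this monotonicity. For a fixed angle, lower bounds with an error tending to zero as $n\to\infty$ were derived by Guruswami and Li \cite{GL} from estimates on eigenvalues. By Theorem 1.3, and for measures in the stated range, caps are extremal for every non-negative kernel supported on $\{\delta\le\la x,y\ra\le1-\delta\}$, monotone or not.

Theorem 1.1 does not follow from \eqref{GBL} by approximation. The functions $f_j$ may live on arbitrarily small scales. Moreover, if $P-R$ is singular, \eqref{GBL} has a non-compact family of extremizers, along which the sign of the spherical correction has to be found. We first lose a factor $e^{o(n)}$, and then remove it by studying a maximizer. Rotation invariance and the second variation force its logarithmic gradients to be almost constant, and the curvature of the sphere leaves a strictly positive term of order four.

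Some restriction on $n$ is necessary in both theorems, but we do not estimate $n_0$. The paper is organized as follows.

\vskip3mm
1. Introduction

2. Dependence on the angles

3. A subexponential bound from Gauss space

4. Extremal functions

5. Moments and integration by parts

6. Proof of Theorem 1.1

7. Sharpness of the assumptions

8. Reduction of Theorem 1.3 to nearly spherical caps

9. Proof of Theorem 1.3

\section{{\bf Dependence on the angles}}

\noindent
On spherical harmonics of degree $d$, the operator $S_t$ acts as multiplication by a normalized Gegenbauer polynomial $\lambda_d(t)$. By Laplace's formula \cite{Mu},
$$
\lambda_d(t)=\E\,\zeta^d,\qquad \zeta=t+i\sqrt{1-t^2}\,\xi,
$$
where $\xi$ is a coordinate of a uniform point of $\S^{n-2}$. Since $|\zeta|\le1$,
\begin{equation}\label{second}
|\lambda_d(t)|\le\E\,|\zeta|^2\le t^2+\frac1{n-1},\qquad d\ge2.
\end{equation}

{\bf Lemma 2.1.} {\sl Let $N\ge1$, $n\ge2N+5$ and $|t|\le1-\delta$. The map $t\mapsto S_t$ is $N$ times differentiable in the operator norm of $L^2(\sigma)$, and its $N$-th derivative is bounded by a constant depending on $N$ and $\delta$ only.}

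\vskip3mm
{\bf Proof.} We have $|\zeta|^2=1-(1-t^2)(1-\xi^2)$. Hence, for $k\le N+1$,
$$
|\partial_t^k\zeta^d|\le Cd^k|\zeta|^{(d-k)^+}\le C'(1-\xi^2)^{-k}
$$
uniformly in $d$. The density of $\xi$ is proportional to $(1-\xi^2)^{(n-4)/2}$. So the expectation of the right-hand side is finite for $n\ge2k+3$, and it decreases with $n$. It remains to apply Taylor's formula to each $\lambda_d$. \qed

\vskip3mm
We regard a correlation matrix $T$ as the point $(T_{ij})_{i<j}$ of a Euclidean space. For bounded complex-valued functions $f_j$, put
$$
\F(T)=\int\prod_{j=1}^m f_j(x_j)\,d\mu_T(x).
$$

{\bf Lemma 2.2.} {\sl If $T\ge\frac\delta2I_m$ and $n\ge m+2N+3$, then, for all $i<j$,}
$$
\Big|\frac{\partial^N\F}{\partial T_{ij}^N}(T)\Big|\le C(N,\delta)\prod_{l=1}^m\|f_l\|_\infty.
$$

{\bf Proof.} Let $(i,j)=(1,2)$. Condition on $x_3,\dots,x_m$, whose law does not involve $T_{12}$. The projections of $x_1,x_2$ onto the span of these points are then fixed and do not depend on $T_{12}$. The same is true of the lengths of the orthogonal components. The directions of these components have the law $\mu_\tau$ on $\S^{n-m+1}$, where $\tau$ is an affine function of $T_{12}$.

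The Gram matrix of the two components is a Schur complement of $T$, so it is at least $\frac\delta2I_2$. Hence $|\tau|\le1-\delta/2$ and $|\partial\tau/\partial T_{12}|\le2/\delta$, and Lemma 2.1 applies. \qed

\section{{\bf A subexponential bound from Gauss space}}

\noindent
In Sections 3--6 we assume that $\delta I_m\le R\le P$ and write $c_j=1/p_j$. Positive constants $c,C$ depend on $m,\delta,p_1,\dots,p_m$ only. All terms $o(1)$ tend to zero as $n\to\infty$, uniformly in $R$ and in the functions and measures involved. We call a correlation matrix $T$ {\it close to $R$} if $|T_{ij}-R_{ij}|\le1/n$ for all $i,j$. A density means a probability density with respect to $\sigma$.

\vskip4mm
{\bf Proposition 3.1.} {\sl For every $\ep>0$ there is $\kappa>1$ such that, for all large $n$, all $T$ close to $R$ and all densities $F_j$,}
$$
\int\prod_{j=1}^mF_j(x_j)^{\kappa c_j}\,d\mu_T(x)\le e^{\ep(\kappa-1)n}.
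$$

{\bf Proof.} Let $h>0$ be small and $n\ge1/h$. Put $q_j=p_j/(1+2h)>1$ and
$$
R'=(1-C_0h)R+C_0hI_m,\qquad C_0=\max_j\frac{2p_j}{p_j-1}.
$$
Then $\delta I_m\le R'\le{\rm diag}(q_1,\dots,q_m)$. We apply \eqref{GBL}, with $R'$ and $q_j$, to the functions $|f_j(z/|z|)|$ restricted to the shell $n\le|z|^2\le n+1$. This shell has Gaussian measure at least $c/\sqrt n$.

If $z_1,\dots,z_m$ lie in the shell and their directions have Gram matrix $T'$, then $\la z_i,z_j\ra=nT'_{ij}+O(1)$. So the joint Gaussian density with respect to $\gamma_n^{\otimes m}$ is at least
$$
c\,(\det R')^{-n/2}\exp\Big\{-\frac n2\,\big({\rm Tr}(R'^{-1}T')-m\big)\Big\}.
$$
Under $\sigma^{\otimes m}$, the Gram matrix has density $a_n(\det T')^{(n-m-1)/2}$. Since $\det T'\le1$, this is at least $c\,(\det T')^{n/2}$. We arrive at
$$
\int|\F(T')|\,e^{-nJ(T')}\,dT'\le Cn^{m/2}\prod_j\|f_j\|_{q_j},
$$
where $2J(T')={\rm Tr}(R'^{-1}T')-m-\log\det(R'^{-1}T')$. The function $J$ vanishes at $R'$ together with its gradient. Therefore, if $Q$ is the cube with center $T$ and side $2h$,
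\begin{equation}\label{thick}
\int_Q|\F(T')|\,dT'\le Cn^{m/2}e^{Ch^2n}\prod_j\|f_j\|_{q_j}.
\end{equation}

We remove the average by interpolation, as is customary for singular averaging operators. Put $D_0=m(m-1)/2$ and $\theta=h/(1+2h)$, and fix an integer $N>D_0/\theta$. Let $\chi$ be a bounded function on $[-1,1]$ with integral one and with vanishing moments of orders $1,\dots,N-1$. Define the multilinear forms
$$
\F_k=\int_{[-1,1]^{D_0}}\F(T+h2^{-k}a)\prod_{i<j}\chi(a_{ij})\,da,\qquad k\ge0.
$$
By \eqref{thick}, and by Lemma 2.2 applied to one entry at a time,
$$
|\F_k|\le C_h2^{kD_0}n^{m/2}e^{Ch^2n}\prod_j\|f_j\|_{q_j},\qquad
|\F_k-\F(T)|\le C_h2^{-kN}\prod_j\|f_j\|_\infty.
$$
Apply the multilinear Riesz--Thorin theorem to $\F_0$ and to each $\F_{k+1}-\F_k$, with weight $\theta$ on the $L^\infty$ bounds. The resulting exponents are $q_j/(1-\theta)=p_j/\kappa$ with $\kappa=1+h$. The norms are summable over $k$, because $N\theta>D_0$. Thus
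$$
|\F(T)|\le C_h\,n^{m/2}e^{Ch^2n}\prod_j\|f_j\|_{p_j/\kappa}.
$$
If $Ch<\ep/2$, the constant is at most $e^{\ep hn}$ for large $n$. It remains to take truncations of $F_j^{\kappa c_j}$ for $f_j$. \qed

\vskip4mm
{\bf Corollary 3.2.} {\sl Fix $\gamma>0$. Let $\mu$ be a mixture of the laws $\mu_T$ with $T$ close to $R$, and let $\mu(E)\le e^{-\gamma n}$. Then, for all densities $F_j$,}
$$
\int_E\prod_jF_j(x_j)^{c_j}\,d\mu=o(1).
$$

Indeed, take $\ep=\gamma/2$. By H\"older's inequality, the integral is at most $e^{-\gamma(\kappa-1)n/(2\kappa)}$.

\section{{\bf Extremal functions}}

\noindent
Fix $0<\eta\le1/n$. Let $\mu=\int\mu_T\,k(T)\,dT$, where $k$ is a smooth probability density supported on the matrices with $|T_{ij}-R_{ij}|\le\eta$. Then $\mu$ has a smooth, $O(n)$-invariant density $K$ with respect to $\sigma^{\otimes m}$. Put
$$
\Lambda=\sup\int\prod_jF_j(x_j)^{c_j}\,d\mu\ \ge1,
$$
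where the supremum runs over all densities. We will show that $\Lambda\to1$ as $\eta\to0$, for every fixed large $n$.

The kernel $K$ is a uniform limit of finite sums of product functions. So the multilinear form is weakly continuous on the product of the unit balls of $L^{p_j}(\sigma)$, and the supremum is attained. Fix a maximizer $(F_1,\dots,F_m)$. By the equality case in H\"older's inequality,
\begin{equation}\label{EL}
\Lambda\,F_j(x_j)^{1-c_j}=\int K(x)\prod_{i\ne j}F_i(x_i)^{c_i}\,d\sigma(x_i).
\end{equation}
In particular, the $F_j$ are continuous.

They are also positive. Indeed, pick $x$ with $K(x)\prod_jF_j(x_j)>0$, and consider the set of those $U\in O(n)$ for which $F_j(Ux_j)>0$ for all $j$. By \eqref{EL}, this set is stable under right multiplication by the orthogonal group of each subspace $\{x_i:i\ne j\}^\perp$. These subspaces span $\R^n$ and share a non-zero vector, so their orthogonal groups generate $O(n)$. Thus the $F_j$ are positive, and hence smooth by \eqref{EL}.

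From now on, $X=(X_1,\dots,X_m)$ has the law
$$
d\pi=\Lambda^{-1}\prod_jF_j(x_j)^{c_j}\,d\mu,
$$
and $T$ denotes its Gram matrix. Until the end of Section 6, expectations and norms refer to $\pi$. By \eqref{EL}, $X_j$ has density $F_j$. Using the spherical gradient, put
$$
y_j=c_j\nabla_\S\log F_j(X_j),\qquad s^2=\sum_j\E\,|y_j|^2,\qquad M=P-R\ge0.
$$
Exterior products are equipped with the inner product
$$
\la x\wedge y,x'\wedge y'\ra=\la x,x'\ra\la y,y'\ra-\la x,y'\ra\la x',y\ra.
$$

{\bf Lemma 4.1.} {\sl $a)$ For all bounded functions $\varphi_j\ge0$,
\begin{equation}\label{ground}
\E\prod_j\varphi_j(X_j)^{c_j}\le\prod_j\big(\E\,\varphi_j(X_j)\big)^{c_j}.
\end{equation}
If the expectation on the left is restricted to a set of $\mu$-measure at most $e^{-\gamma n}$, with $\gamma>0$ fixed, then the right-hand side may be multiplied by $o(1)$.

$b)$ For bounded vector-valued functions $g_j=g_j(X_j)$ with mean zero,
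\begin{equation}\label{coercive}
\sum_{i,j}M_{ij}\,\E\la g_i,g_j\ra\ge c\sum_j\E\,|g_j|^2.
\end{equation}

$c)$ For every $j$,
\begin{equation}\label{rot}
\E\Big(\sum_iX_i\wedge y_i\,\Big|\,X_j\Big)=p_j\,X_j\wedge y_j.
\end{equation}

$d)$ We have $\log\Lambda\le Cs^2/n$. Moreover, for any bounded function $\Phi$,}
\begin{equation}\label{hell}
\Big|\E\,\Phi(X)-\int\Phi\,d\mu\Big|\le C\min\Big\{1,\frac s{\sqrt n}\Big\}\,\big(\|\Phi\|_{L^2(\pi)}+\|\Phi\|_{L^2(\mu)}\big).
\end{equation}

{\bf Proof.} For $a)$, apply the definition of $\Lambda$, or Corollary 3.2, to the densities proportional to $\varphi_jF_j$.

For $b)$, it suffices to treat scalar functions. Take $\varphi_j^{c_j}=1+\ep a_jg_j$ in \eqref{ground}, with $a\in\R^m$. The terms of order $\ep^2$ give
$$
\sum_{i,j}a_ia_j\,\E\,g_ig_j\le\sum_jp_ja_j^2\,\E\,g_j^2.
$$
The matrix $R-\delta I_m$ is a sum of matrices of the form $(a_ia_j)$, and its diagonal entries are $1-\delta$. Adding the corresponding inequalities, we get
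$$
\sum_{i,j}M_{ij}\,\E\,g_ig_j\ge\delta\sum_j(p_j-1)\,\E\,g_j^2.
$$

For $c)$, let $A$ be an antisymmetric matrix. Replace $x_j$ with $e^{\ep A}x_j$ in \eqref{EL} and make the same change in the variables of integration. Differentiation at $\ep=0$ yields
$$
(p_j-1)\la y_j,AX_j\ra=\E\Big(\sum_{i\ne j}\la y_i,AX_i\ra\,\Big|\,X_j\Big),
$$
which is \eqref{rot}.

For $d)$, let $H\ge0$ be the relative entropy of $\pi$ with respect to $\mu$. The logarithmic Sobolev inequality on the sphere \cite{MW} gives
$$
H+\log\Lambda=\sum_jc_j\int F_j\log F_j\,d\sigma\le\sum_j\frac{c_j}{2(n-1)}\int\frac{|\nabla_\S F_j|^2}{F_j}\,d\sigma\le\frac{Cs^2}n.
$$
The function $\psi=\sqrt{d\pi/d\mu}$ satisfies $\|\psi-1\|^2_{L^2(\mu)}\le\min\{2,H\}$. Now apply Cauchy's inequality to $\int\Phi\,(\psi+1)(\psi-1)\,d\mu$. \qed

\vskip3mm
Take the inner product of \eqref{rot} with $X_j\wedge y_j$, integrate, and sum over $j$. This gives the identity on which the proof rests:
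\begin{equation}\label{key}
\E\,\mathcal Q=0,\qquad\mathcal Q=\sum_jp_j|y_j|^2-\Big|\sum_jX_j\wedge y_j\Big|^2.
\end{equation}
The use of symmetries to produce test functions for a second variation is well known. See Frank and Lieb \cite{FL} for the sphere, and Barchiesi, Brancolini and Julin \cite{BBJ} for Gauss space.

\section{{\bf Moments and integration by parts}}

\noindent
If $\sum_jc_j\le1$, then \eqref{main} follows from H\"older's inequality. So we assume that $\sum_jc_j>1$. For $\ep>0$, consider the event
$$
E_\ep=\big\{|\la X_i,y_j\ra|>\ep|y_j|\ \text{ for some }i,j\big\}.
$$
Under $\mu$, given $X_j$, the component of $X_i$ orthogonal to $X_j$ has a uniform direction. By spherical concentration,
$$
\mu(E_\ep)\le2m^2e^{-(n-2)\ep^2/2}.
$$
Thus the second part of Lemma 4.1\,$a)$ applies to $E_\ep$. It also applies to the events $\{|\la X_j,a\ra|>\ep\}$ with $|a|=1$, which shows that
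\begin{equation}\label{smallcov}
\sup_{|a|=1}\E\la X_j,a\ra^2=o(1).
\end{equation}

{\bf Lemma 5.1.} {\sl For large $n$, we have $\|y_j\|_6\le Cs$ for all $j$. Moreover, $s=o(n)$.}

\vskip3mm
{\bf Proof.} Let $g_j=p_j|y_j|$ and fix $q\ge2$. Take the inner product of \eqref{rot} with $g_j^{q-2}X_j\wedge y_j$, integrate, and sum over $j$. We get
\begin{equation}\label{qmom}
\sum_jc_j\,\E\,g_j^q\le\E\sum_{i,j}\theta_{ij}\,c_ic_j\,g_ig_j^{q-1}.
\end{equation}
Here one may always take $\theta_{ij}=1$. Since $|T_{ij}|\le1-\delta+\eta$ for $i\ne j$, we may and do take $\theta_{ij}=1-\delta/2$ for $i\ne j$ outside the event $E=E_{\sqrt\delta/2}$.

For a non-empty $J\subset\{1,\dots,m\}$, put
$$
c(J)=\sum_{j\in J}c_j,\qquad\Pi_J=\prod_{j\in J}g_j^{\,qc_j/c(J)}.
$$
We claim that, with some $\beta>0$ and $C$ which may also depend on $q$,
\begin{equation}\label{point}
\sum_{i,j}\theta_{ij}c_ic_jg_ig_j^{q-1}\le(1-\beta)\sum_jc_jg_j^q+C\sum_{c(J)>1}\Pi_J+C\,1_E\sum_{c(J)=1}\Pi_J.
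\end{equation}
We treat $E$ and its complement separately. By homogeneity, one may assume that $\sum_jc_jg_j^q=1$. By compactness, it then suffices to show that the left-hand side is less than one whenever the last two terms vanish.

Let $J$ be the support of $(g_j)$. By Chebyshev's sum inequality,
$$
\Big(\sum_ic_ig_i\Big)\Big(\sum_jc_jg_j^{q-1}\Big)\le c(J).
$$
On $E$ we have $c(J)<1$, as required. Outside $E$ we have $c(J)\le1$. If $J$ has at least two elements, the factors $\theta_{ij}<1$ make the inequality strict. Otherwise $c(J)=c_j<1$. This proves \eqref{point}.

Let $c_*$ be the smallest value of $c(J)$ exceeding one. By Lemma 4.1\,$a)$,
$$
\E\,\Pi_J\le\max_j\|g_j\|_{q/c_*}^q\ \ \text{if }c(J)>1,\qquad
\E\,1_E\Pi_J\le o(1)\max_j\|g_j\|_q^q\ \ \text{if }c(J)=1.
$$
Together with \eqref{qmom} and \eqref{point}, this gives $\max_j\|g_j\|_q\le C\max_j\|g_j\|_{q/c_*}$ for large $n$. Finitely many steps, starting from $q=6$, prove the first assertion.

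To prove the second one, write
$$
\mathcal Q=\sum_{i,j}(P-T)_{ij}\la y_i,y_j\ra+\sum_{i,j}\la X_i,y_j\ra\la X_j,y_i\ra.
$$
For any fixed $\ep>0$, the expected absolute value of the last sum is at most $C\ep^2s^2+Cs^2\pi(E_\ep)^{1/2}$. Hence it is $o(s^2)$, and \eqref{key} yields $\sum M_{ij}\,\E\la y_i,y_j\ra=o(s^2)$. Since $M\ge0$, it follows from \eqref{coercive} that
$$
\sum_j\E\,|y_j-\E y_j|^2=o(s^2).
$$
On the other hand, integration by parts on the sphere gives
\begin{equation}\label{mean}
p_j\,\E y_j=\int\nabla_\S F_j\,d\sigma=(n-1)\,\E X_j.
\end{equation}
By \eqref{smallcov}, this vector has length $o(n)$. Therefore $s=o(n)$. \qed

\vskip3mm
Put
$$
\omega=\frac1{\sqrt n}+\frac sn=o(1),\qquad X_{ij}=X_j-T_{ij}X_i.
$$

{\bf Lemma 5.2.} {\sl For every $a\in\R^n$,
\begin{equation}\label{lin}
\|\la X_i,a\ra\|_6\le C\omega|a|,
\end{equation}
and the same holds under $\mu$. If $w=w(X_i)$ is a bounded tangent vector field, then
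\begin{equation}\label{ibp1}
(n-2)\,\E\la X_{ij},w\ra=\sum_l\E\Big[(T_{jl}-T_{ij}T_{il})\la w,y_l\ra-\la X_{ij},y_l\ra\la X_{il},w\ra\Big],
\end{equation}
\begin{equation}\label{ibp2}
\E\la X_j,w\ra^2\le\frac Cn\,\E\,|w|^2+\frac C{n^2}\sum_l\E\,|w|^2|y_l|^2.
\end{equation}
}

{\bf Proof.} Let $\ell(x)=\la x,a\ra$. Integrating $\Delta_\S(\ell^6)$ by parts against $F_i$, we get
$$
(n-1)\,\E\,\ell^6\le5|a|^2\,\E\,\ell^4+p_i|a|\,\E\,|\ell|^5|y_i|.
$$
So $(n-1)\|\ell\|_6^2\le5|a|^2+Cs|a|\,\|\ell\|_6$, which gives \eqref{lin}. Under $\mu$ the last term is absent.

Next, condition on $X_i$ and $T$. The conditional law of $X$ has density proportional to $\prod_{l\ne i}F_l^{c_l}$ with respect to a measure invariant under the rotations of $X_i^\perp$. Let $\mathcal L$ be the sum of the squares of the standard generators of these rotations. On functions of $X_{ij}\in X_i^\perp$ it acts as the spherical Laplacian. Integration by parts gives
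$$
\E\big(\mathcal Lh(X_{ij})\,|\,X_i,T\big)=-\E\Big(\Big\la X_{ij}\wedge\nabla h(X_{ij}),\sum_lX_{il}\wedge y_l\Big\ra\,\Big|\,X_i,T\Big).
$$
For $h(z)=\la z,w\ra$ we have $\mathcal Lh=-(n-2)h$, and \eqref{ibp1} follows. For $h(z)=\la z,w\ra^2$ we have $\mathcal Lh=2|z|^2|w|^2-2(n-1)h$. Since $\la X_{ij},w\ra=\la X_j,w\ra$, this gives
$$
(n-1)\,\E\la X_j,w\ra^2\le\E\,|w|^2+\E\Big[|\la X_j,w\ra|\,|w|\sum_l|y_l|\Big].
$$
Now \eqref{ibp2} follows from the arithmetic-geometric mean inequality. \qed

\section{{\bf Proof of Theorem 1.1}}

\noindent
We split off from $y_j$ the spherical gradient of a linear function. By \eqref{smallcov}, for large $n$ there are unique vectors $b_j\in\R^n$ such that
$$
y_j=b_j-\la X_j,b_j\ra X_j+r_j,\qquad\E r_j=0.
$$
Here $r_j=r_j(X_j)$ is a tangent field. Put $\alpha_{ij}=\la X_i,b_j\ra$, $|b|^2=\sum_j|b_j|^2$, and
$$
V=\sum_j\E\,|r_j|^2,\qquad W=\sum_{i,j}M_{ij}\la b_i,b_j\ra\ge0,\qquad D=V+W+\frac{|b|^4}{n^2}.
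$$
By Lemmas 5.1 and 5.2,
$$
|b|\le Cs,\qquad\|r_j\|_6\le Cs,\qquad\|\alpha_{ij}\|_6\le C\omega|b|.
$$
Since $s\le|b|+\sqrt V$ and $\sqrt V\le Cs=o(n)$, we have $s^2/n\le C\sqrt D$. We will also use
\begin{equation}\label{elem}
\omega\,\min\Big\{1,\frac s{\sqrt n}\Big\}\le\frac{2s}n.
\end{equation}
Finally, the vectors $d_i=\sum_jM_{ij}b_j$ satisfy $|d_i|^2\le CW$, because $M^2\le CM$.

The vector $b_j+r_j=y_j+\alpha_{jj}X_j$ has the same exterior product with $X_j$ as $y_j$, and its squared length is $|y_j|^2+\alpha_{jj}^2$. Substituting it in \eqref{key} and expanding, we obtain $\mathcal Q=Q_1+Q_2+Q_3+Q_4$, where
\begin{align*}
Q_1&=\sum_{i,j}(P-T)_{ij}\la b_i+r_i,b_j+r_j\ra, &
Q_2&=\sum_{i,j}\la X_i,r_j\ra\la X_j,r_i\ra,\\
Q_3&=-\sum_{i,j}(P-T)_{ij}\,\alpha_{ii}\,\alpha_{ij}, &
Q_4&=\sum_{i,j}\alpha_{ij}\la X_{ij},y_i+r_i\ra.
\end{align*}
Let us estimate the four expectations.

\vskip2mm
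{\it The first term.} Since $\E r_j=0$, \eqref{coercive} gives
$$
\E\,Q_1\ge W+cV-C\eta s^2.
$$

{\it The second term.} We have $\E\,|r_i|^2|y_l|^2\le\|r_i\|_2\|r_i\|_6\|y_l\|_6^2\le Cs^3\sqrt V$. Hence, by \eqref{ibp2},
$$
|\E\,Q_2|\le\frac{CV}n+C\,\frac sn\cdot\frac{s^2}n\sqrt V=o(1)D.
$$

{\it The third term.} Up to an error $C\eta s^2$, we have $Q_3=-\sum_i\la X_i,b_i\ra\la X_i,d_i\ra$. The $\mu$-mean of this expression is $-W/n$. By \eqref{hell}, \eqref{lin} and \eqref{elem},
$$
|\E\,Q_3|\le\frac Wn+C\omega\,\frac{s^2}n\sqrt W+C\eta s^2\le o(1)D+C\eta s^2.
$$

{\it The fourth term.} Apply \eqref{ibp1} to $w=\alpha_{ij}(y_i+r_i)$, which is a tangent field depending on $X_i$ only. Then substitute $y_l=b_l-\alpha_{ll}X_l+r_l$ throughout. With $G_{il}=\la b_i,b_l\ra$, the result has the form
\begin{equation}\label{four}
(n-2)\,\E\,Q_4=\sum_{i,j,l}\E\big[\alpha_{ij}(T_{jl}-T_{ij}T_{il})\big]\,G_{il}+\E\,\Phi+\E\,\Psi.
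\end{equation}
Here $\Phi$ is a homogeneous cubic polynomial in the variables $\alpha_{ij}$, whose coefficients are bounded functions of $T$. The function $\Psi$ collects the terms containing some $r_l$, so that
$$
|\Psi|\le C\,\max_{i,j}|\alpha_{ij}|\ \max_l|r_l|\ \big(|b|+\max_l|r_l|\big).
$$
By H\"older's inequality, $\frac1n\,\E\,|\Psi|\le C\omega\,\frac{s^2}n\sqrt V=o(1)D$.

The function $\Phi$ changes sign under $X\mapsto-X$, so its $\mu$-mean is zero. Its $L^2$ norms under $\pi$ and $\mu$ are at most $C\omega^3s^3$. By \eqref{hell} and \eqref{elem},
$$
\frac1n\,|\E\,\Phi|\le C\omega^2\,\frac{s^4}{n^2}=o(1)D.
$$

In the first sum in \eqref{four} we replace $T$ with $R$. This changes $\E\,Q_4$ by at most $C\eta s^3/n\le C\eta s^2$. By \eqref{mean},
$$
(n-1)\,\E\,\alpha_{ij}=p_i\la\E y_i,b_j\ra=p_iG_{ij}+O(\omega|b|^2).
$$
Therefore
$$
\E\,Q_4\ge\frac1{(n-1)(n-2)}\sum_ip_i\sum_{j,l}(R_{jl}-R_{ij}R_{il})\,G_{ij}G_{il}-o(1)D-C\eta s^2.
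$$
For a fixed $i$, the entries $R_{jl}-R_{ij}R_{il}$ vanish if $j=i$ or $l=i$. The remaining entries form a Schur complement of $R$, which is at least $\delta I_{m-1}$. So the triple sum is at least $\delta\sum_{i\ne j}G_{ij}^2$.

The diagonal entries of $G$ are controlled by the identity
$$
(p_i-1)\,G_{ii}=\sum_{j\ne i}R_{ij}G_{ij}+\la b_i,d_i\ra.
$$
It gives $|b|^4\le C\sum_{i\ne j}G_{ij}^2+C|b|^2W$. As $|b|=o(n)$, we conclude that
$$
\E\,Q_4\ge c\,\frac{|b|^4}{n^2}-o(1)D-C\eta s^2.
$$

\vskip2mm
Adding the four estimates and using \eqref{key}, we arrive at
$$
0\ge(c-o(1))\,D-C\eta s^2.
$$
Hence there is $n_0$, independent of $\eta$ and $R$, such that $D\le C\eta n^2$ for all $n\ge n_0$. By Lemma 4.1\,$d)$,
$$
\log\Lambda\le\frac{Cs^2}n\le C\sqrt D\le Cn\sqrt\eta.
$$
Fix $n\ge n_0$ and let $\eta\to0$. Then $\Lambda\to1$, while $\mu\to\mu_R$ weakly. This proves \eqref{main} for continuous functions. Since $\mu_R$ has marginals $\sigma$, the inequality extends to bounded functions by approximation in $L^1(\sigma)$ with uniformly bounded continuous functions, and then to all $f_j\ge0$ by monotone convergence. \qed

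\section{{\bf Sharpness of the assumptions}}

\noindent
{\it The condition $R\le P$.} Apply \eqref{main} to $f_j(x)=1+\ep a_j\la x,e\ra$ with $|e|=1$. The terms of order $\ep^2$ give
$$
2\sum_{i<j}R_{ij}a_ia_j\le\sum_j(p_j-1)a_j^2.
$$
So $R\le P$ is necessary in every dimension. For $m=2$, $p_1=q/(q-1)$ and $p_2=p$, this condition reads $t^2\le\frac{p-1}{q-1}$. It also keeps $|t|$ away from one when $p<q$. Thus Corollary 1.2 is proved.

\vskip2mm
{\it The dimension.} Let $f$ be the indicator of the band $|\la x,e\ra-t|\le\ep$, where $|t|<1$. Then $S_tf=1$ on the cap of radius $\ep$ about $e$. If $\|S_tf\|_q\le\|f\|_p$, then $\ep^{(n-1)/q}=O(\ep^{1/p})$ as $\ep\to0$. This forces $n-1\ge q/p$. The same band and cap show that \eqref{main} fails in all dimensions if one of the exponents equals one and another is finite.

\vskip2mm
{\it Non-degeneracy.} Take three coplanar unit vectors at angles $2\pi/3$, and $p_j=3/2$. Then $R\le P$, so \eqref{GBL} holds. For the indicators of caps of radius $\ep$ about these vectors, the two sides of \eqref{main} have orders $\ep^{2n-3}$ and $\ep^{2n-2}$. Hence \eqref{main} fails for every $n$.

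\vskip2mm
{\it The measures in Theorem 1.3.} A cap of angular diameter less than $\arccos t$ contains no pair at that angle. A union of two smaller caps with the same total measure may contain a set of such pairs of positive $\mu_t$-measure. So \eqref{caps} fails for some sets of exponentially small measure. We do not know whether it holds for all measures between $e^{-cn}$ and $1-e^{-cn}$.

In that range, as for all other sets, Theorem 1.1 still gives
$$
\mu_t(A\times A)\le\sigma(A)^{2/(1+t)},\qquad0<t<1,\ \ n\ge n_0(t).
$$
More generally, let $R\ne I_m$ be positive definite with largest eigenvalue $\lambda$. For $n\ge n_0(R)$, a randomly rotated copy of the configuration falls into $A$ with probability at most $\sigma(A)^{m/\lambda}$.

\section{{\bf Reduction of Theorem 1.3 to nearly spherical caps}}

\noindent
We use the dimension-free stability of Borell's theorem, proved by Mossel and Neeman \cite{MN}, in the following qualitative form.

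\vskip4mm
{\bf Theorem 8.1} (\cite{MN}). {\sl Fix $0<\rho<1$, and let $Z_1,Z_2$ be $\rho$-correlated standard Gaussian vectors in $\R^n$. Let $A_n,B_n\subset\R^n$ have Gaussian measures bounded away from $0$ and $1$. Suppose that $\P\{Z_1\in A_n,\,Z_2\in B_n\}$ differs by $o(1)$ from its value for parallel half-spaces of the same measures. Then there are half-spaces $H_n,H'_n$ with a common inner normal such that}
$$
\gamma_n(A_n\triangle H_n)+\gamma_n(B_n\triangle H_n')\to0.
$$

Suppose that Theorem 1.3 is false. Then, along a sequence $n\to\infty$, there are $t$ and sets $A,B$ which are not concentric caps up to null sets, but satisfy
\begin{equation}\label{contra}
\mu_t(A\times B)\ge\mu_t(A^*\times B^*).
\end{equation}
Passing to a subsequence, we may assume that
$$
t\to\rho\in(0,1),\qquad\sigma(A)\to\gamma_1([z_1,\infty)),\qquad\sigma(B)\to\gamma_1([z_2,\infty))
$$
with $z_1,z_2\in\R$.

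\vskip4mm
{\bf Lemma 8.2.} {\sl For large $n$, the common center $e$ of $A^*$ and $B^*$ may be chosen so that $\int_Ax\,d\sigma$ is a multiple of $e$ and}
$$
\sigma(A\triangle A^*)+\sigma(B\triangle B^*)\to0.
$$

{\bf Proof.} The directions of $Z_1$ and $Z_2$ have the joint law $\E\,\mu_\tau$, where
$$
\tau=\frac{\la Z_1,Z_2\ra}{|Z_1|\,|Z_2|}\to\rho\quad\text{in probability}.
$$
Denote by $\hat A$ the cone over $A$. By Lemma 2.1 with $N=1$,
$$
\P\{Z_1\in\hat A,\,Z_2\in\hat B\}=\mu_t(A\times B)+o(1),
$$
and the same holds for $A^*,B^*$. Since $|Z_1|/\sqrt n\to1$ in probability, the cones over these caps differ from parallel half-spaces by sets of measure $o(1)$. In view of \eqref{contra} and Borell's inequality, Theorem 8.1 applies to $\hat A,\hat B$. It gives the required approximation for some center $e'$.

By Bessel's inequality,
$$
\sqrt n\,\Big|\int(1_A-1_{A^*})\,x\,d\sigma\Big|\le\sigma(A\triangle A^*)^{1/2}\to0.
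$$
The vector $\sqrt n\int_{A^*}x\,d\sigma$ is a positive multiple of $e'$, with length bounded away from zero. So the direction $e$ of $\int_Ax\,d\sigma$ satisfies $|e-e'|\to0$. Replacing $e'$ with $e$ changes the half-spaces, and hence the caps, by sets of measure $o(1)$. \qed

\section{{\bf Proof of Theorem 1.3}}

\noindent
It remains to show that concentric caps are strict local maximizers, up to rotations, in a neighborhood whose size does not depend on $n$. We use a second order expansion in boundary harmonics, a device familiar from the work of Fuglede \cite{Fu} and Christ \cite{Ch}. The dimension-free control of the errors comes from Corollary 1.2.

Write
$$
x=\frac z{\sqrt n}\,e+\sqrt{1-\frac{z^2}n}\ \theta,\qquad|z|<\sqrt n,\quad\theta\in\S^{n-2}.
$$
Then $A^*=\{z\ge\zeta_1\}$ and $B^*=\{z\ge\zeta_2\}$, where $\zeta_i\to z_i$. Under $\sigma$, the point $\theta$ is uniform and independent of $z$. The density $w$ of $z$ converges locally uniformly to the standard normal density.

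Under $\mu_t$, given the height $z$ of the first point, the height of the second point is
\begin{equation}\label{height}
z'=tz+\sqrt{(1-t^2)(1-z^2/n)}\ \sqrt n\,\xi,
\end{equation}
with $\xi$ as in Section 2. Let $k(z'|z)$ be its conditional density. Then $w(z)k(z'|z)$ converges locally uniformly to the normal density on the plane with correlation $\rho$. Denote by $K_0$ the value of the latter at $(z_1,z_2)$. Given $(z,z')$, the pair $(\theta,\theta')$ has the law $\mu_\tau$ on $\S^{n-2}$, where
$$
\tau=\tau(z,z')=\frac{t-zz'/n}{\sqrt{(1-z^2/n)(1-z'^2/n)}}.
$$

The functions $f=1_A-1_{A^*}$ and $g=1_B-1_{B^*}$ have mean zero. Put $\varphi_1=S_t1_{B^*}$ and $\varphi_2=S_t1_{A^*}$. These functions depend on $z$ only. By \eqref{height}, they are non-decreasing for large $n$, since the derivative of $(tz-\zeta_i)/\sqrt{1-z^2/n}$ has the sign of $t-\zeta_iz/n>0$. Therefore
\begin{equation}\label{expand}
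\mu_t(A\times B)-\mu_t(A^*\times B^*)=\la f,S_tg\ra-L,
\end{equation}
where
$$
L=\int|f|\,|\varphi_1-\varphi_1(\zeta_1)|\,d\sigma+\int|g|\,|\varphi_2-\varphi_2(\zeta_2)|\,d\sigma.
$$

Fix a small $\ep>0$. Below, the constants $c,C$ and those in $O(\ep)$ do not depend on $n$ or $\ep$, while $o(1)$ refers to $n\to\infty$ with $\ep$ fixed. By \eqref{height}, the derivatives $\varphi_i'$ converge locally uniformly to their Gaussian counterparts, and $w(\zeta_i)\varphi_i'(\zeta_i)\to\rho K_0$. Hence
\begin{equation}\label{slope}
w(z)\,|\varphi_i(z)-\varphi_i(\zeta_i)|=\big(\rho K_0+O(\ep)+o(1)\big)\,|z-\zeta_i|,\qquad|z-\zeta_i|\le\ep.
\end{equation}
For all other $z$, monotonicity gives $|\varphi_i(z)-\varphi_i(\zeta_i)|\ge c\ep$. In particular $L>0$, while $L\to0$ by Lemma 8.2.

Fix $p$ with $1+\rho<p<2$, and let $q=p/(p-1)$. By Corollary 1.2, for large $n$ the operators $S_\tau$ with $|\tau|\le p-1$ are contractions from $L^p$ to $L^q$, both on $\S^{n-1}$ and on $\S^{n-2}$. The same is true with any smaller exponent exceeding $1+\rho$ in place of $p$. Interpolating this bound with the $L^2$ bound of Lemma 2.1, we get
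\begin{equation}\label{cont}
\|S_\tau-S_\rho\|_{p\to q}\to0\quad\text{as }\tau\to\rho,\ \text{ uniformly in large }n.
\end{equation}

Let $f_0=f\,1_{\{|z-\zeta_1|\le\ep\}}$ and $f_1=f-f_0$. Define $g_0,g_1$ in the same way using $\zeta_2$. We have $\|f_1\|_1+\|g_1\|_1\le CL/\ep$. These functions take the values $0,\pm1$ only, and $p<2$, so
\begin{equation}\label{far}
\|f_1\|_p+\|g_1\|_p=o(\sqrt L).
\end{equation}
For the parts near the boundaries we claim that
\begin{equation}\label{near}
\int\|f_0(z,\cdot)\|_{L^p(\S^{n-2})}\,dz\le C\sqrt L,
\end{equation}
and likewise for $g_0$. Indeed, the function $a(z)=\|f_0(z,\cdot)\|_p^p$ is at most one, and $\int|z-\zeta_1|\,a(z)\,dz\le CL$ by \eqref{slope}. By H\"older's inequality, the integral in \eqref{near} is at most
$$
2\sqrt L+(CL)^{1/p}\Big(\int_{|y|>\sqrt L}|y|^{-q/p}\,dy\Big)^{1/q}\le C\sqrt L.
$$

{\it Terms away from the boundaries.} By \eqref{far},
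$$
|\la f_1,S_tg_1\ra|\le\|f_1\|_p\,\|g_1\|_p=o(L).
$$
To estimate $\la f_1,S_tg_0\ra$, choose $s_0>0$ such that $\rho/\sqrt{1-s_0^2}<p-1$. If $|z|\le s_0\sqrt n$ and $|z'-\zeta_2|\le\ep$, then $|\tau(z,z')|\le p-1$ and $k(z'|z)\le C$ for large $n$. We have
$$
S_tg_0(z,\cdot)=\int k(z'|z)\,S_{\tau(z,z')}\,g_0(z',\cdot)\,dz'.
$$
So, by \eqref{near}, this function has norm at most $C\sqrt L$ in $L^q(\S^{n-2})$. By \eqref{far}, the region $|z|\le s_0\sqrt n$ contributes $o(L)$.

If $|z|>s_0\sqrt n$, then \eqref{height} and Chebyshev's inequality give
$$
|S_tg_0|\le\P\{|z'-\zeta_2|\le\ep\,|\,z\}=o(1)
$$
uniformly in $z$. This region contributes $o(1)\|f_1\|_1=o(L)$. The term $\la f_0,S_tg_1\ra$ is treated in the same way. Thus
\begin{equation}\label{red}
\la f,S_tg\ra=\la f_0,S_tg_0\ra+o(L).
\end{equation}

{\it The main term.} On $\S^{n-2}$, put
$$
u(\theta)=\int f_0(z,\theta)\,dz,\qquad v(\theta)=\int g_0(z,\theta)\,dz.
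$$
For $|z-\zeta_1|\le\ep$ and $|z'-\zeta_2|\le\ep$, the joint density of the heights is $K_0+O(\ep)+o(1)$, and $\tau(z,z')=\rho+o(1)$. By \eqref{cont} and \eqref{near},
\begin{equation}\label{bdry}
\la f_0,S_tg_0\ra=K_0\la u,S_\rho v\ra+(O(\ep)+o(1))\,L.
\end{equation}
The function $f_0$ takes values in $[0,1]$ for $z<\zeta_1$ and in $[-1,0]$ for $z>\zeta_1$. Hence $\int|z-\zeta_1|\,|f_0(z,\theta)|\,dz\ge u(\theta)^2/2$, and \eqref{slope} gives
\begin{equation}\label{loss}
L\ge\big(\rho K_0+O(\ep)+o(1)\big)\,\frac{\|u\|_2^2+\|v\|_2^2}2.
\end{equation}

Next we show that $u$ has almost no component of degree $0$ or $1$. Let $Y$ be a harmonic of degree $d\in\{0,1\}$ on $\S^{n-2}$ with $\|Y\|_2=1$. Then $\|Y\|_q\le C$. Since $f$ has mean zero and $\int fx\,d\sigma$ is a multiple of $e$,
$$
\int f\,\Big(1-\frac{z^2}n\Big)^{d/2}\,Y(\theta)\,d\sigma=0.
$$
The contribution of $f_1$ to this integral is $o(\sqrt L)$, by \eqref{far}. By \eqref{near}, the contribution of $f_0$ is $w(\zeta_1)\la u,Y\ra+(O(\ep)+o(1))\sqrt L$. So the projection of $u$ onto the degrees $0$ and $1$ has norm $(O(\ep)+o(1))\sqrt L$.

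For the higher degrees we use \eqref{second}. Since $\|v\|_2\le C\sqrt L$, we obtain
$$
\la u,S_\rho v\ra\le\rho^2\,\|u\|_2\|v\|_2+(O(\ep)+o(1))\,L.
$$
Together with \eqref{red}, \eqref{bdry} and \eqref{loss}, this yields
$$
\la f,S_tg\ra\le\big(\rho+O(\ep)+o(1)\big)\,L.
$$
As $\rho<1$, the right-hand side is less than $L$ if $\ep$ is small and $n$ is large. By \eqref{expand}, this contradicts \eqref{contra}. Both the inequality and the equality case are proved. \qed

\end{document}
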